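\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\bb}{\mathbb}
\newcommand{\vphi}{\varphi}
\newcommand{\ovl}{\overline}
\newcommand{\h}{\widehat{h}_{\varphi}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\avg}{\operatorname{avg}}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Orbits on $\bb{P}^1$ and Multiplicative Groups of Finite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\vphi \neq cz^{\pm d}$ be a rational map of degree $d \geq 2$ over $\ovl{\bb{Q}}$ and let $\Gamma$ be a multiplicative group of rank $r$. We show that the orbit of a non-preperiodic point $\alpha$ contains at most $O_d(r+1) + \log_d^+((h(\vphi)+1)/\h(\alpha))$ elements of $\Gamma$. The linear dependence on $r$ is optimal, and the implied constant does not depend on any field of definition. Over an arbitrary field of characteristic zero we obtain a bound $O_{d,\epsilon}((r+1)^{2+\epsilon})$ with no height term. In particular, the conjecture of Krieger et al \cite{KLS15} on $S$-units in orbits holds with a bound polynomial in $|S|$.
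\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\vphi: \bb{P}^1 \to \bb{P}^1$ be a rational map of degree $d \geq 2$ over a number field $K$. Silverman \cite{Sil93} proved that an orbit of $\vphi$ has finitely many points that are $S$-integral relative to a given non-exceptional point. Hsia and Silverman \cite{HS11} bounded their number exponentially in $|S|$, and Yap \cite{Yap23} lowered the bound to $|S|$ times a power of $\log |S|$.

The points that are $S$-integral relative to both $0$ and $\infty$ are the $S$-units, which form a group of rank $|S|-1$. In this paper we replace them by an arbitrary multiplicative group $\Gamma$ of finite rank $r = \dim_{\bb{Q}} \Gamma \otimes \bb{Q}$. Even a group of rank one can involve any number of primes and contain elements of any degree, so bounds in terms of $|S|$ give no bound in terms of $r$. We call $\vphi$ \emph{monomial} if $\vphi(z) = cz^{\pm d}$. These maps must be excluded, as the orbit of $\alpha \neq 0,\infty$ then lies in the group generated by $c$ and $\alpha$.

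\begin{theorem} \label{IntroTheorem1}
Let $\vphi$ be a non-monomial rational map of degree $d \geq 2$ over a number field $K$. There are constants $c_1 = c_1(d)$ and $c_1' = c_1'(K,\vphi)$ such that for every $\alpha \in \bb{P}^1(K)$ and every subgroup $\Gamma \subseteq K^*$ of rank $r$,
$$\left|\{\vphi^n(\alpha) \mid n \geq 0\} \cap \Gamma\right| \leq c_1 r + c_1'.$$
\end{theorem}

Any $r$ elements of $K^*$ lie in a group of rank at most $r$, so linear growth is best possible. Theorem \ref{IntroTheorem1} follows from the Northcott property and our main result, in which no number field appears.

\begin{theorem} \label{IntroTheorem2}
For each $d \geq 2$ there is a constant $c_2 = c_2(d)$ with the following property. If $\vphi \in \ovl{\bb{Q}}(z)$ is non-monomial of degree $d$, $\alpha \in \bb{P}^1(\ovl{\bb{Q}})$ is not preperiodic, and $\Gamma \subseteq \ovl{\bb{Q}}^*$ has rank $r$, then
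$$\left|\{n \geq 0 \mid \vphi^n(\alpha) \in \Gamma\}\right| \leq c_2 (r+1) + \log_d^+\left(\frac{h(\vphi)+1}{\h(\alpha)}\right).$$
\end{theorem}

The last term is the one that occurs in \cite[Theorem 1.2]{Yap23}. It can be removed at the cost of a larger power of $r$.

\begin{theorem} \label{IntroTheorem3}
For each $d \geq 2$ there is a constant $c_3 = c_3(d)$ with the following property. If $\bb{F}$ is a field of characteristic zero, $\vphi \in \bb{F}(z)$ is non-monomial of degree $d$, $\alpha \in \bb{P}^1(\bb{F})$, and $\Gamma \subseteq \bb{F}^*$ has rank $r$, then
$$\left|\{\vphi^n(\alpha) \mid n \geq 0\} \cap \Gamma\right| \leq c_3 (r+1)^2 (\log (r+2))^{12}.$$
\end{theorem}

Krieger, Levin, Scherr, Tucker, Yasufuku and Zieve \cite{KLS15} conjectured that the number of $S$-units in an orbit of a non-monomial map is bounded in terms of $d$ and $|S|$. They deduced this from the Bombieri--Lang conjecture and proved it for several families, including monic polynomials with $S$-integral coefficients. Yap \cite[Theorem 1.3]{Yap23} treated polynomials with a bounded number of places of bad reduction. Taking $\Gamma = O_S^*$ in Theorem \ref{IntroTheorem3} gives the conjecture with the bound $c_3|S|^2(\log(|S|+1))^{12}$. We do not prove the stronger conjecture of \cite{KLS15} on the $S$-units in the whole image $\vphi(K)$, and we do not know whether the exponent $2$ can be replaced by $1$.

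\subsection{Related Results}
Bounds that depend only on the rank are known for unit equations, by Beukers--Schlickewei \cite{BS96} and Evertse--Schlickewei--Schmidt \cite{ESS02}, and they are exponential in $r$. They do not apply directly here: knowing that $\vphi(x) \in \Gamma$ does not place the linear factors of $\vphi(x)$ in a group of bounded rank.

Orbit points in a fixed finitely generated group have been studied by B\'erczes--Ostafe--Shparlinski--Silverman \cite{BOSS21} and Bell--Chen--Hossain \cite{BCH21}. For one fixed orbit, a bound $r+O(1)$ would follow from the existence of primitive prime divisors, which in general is known only under the $abc$ conjecture \cite{GNT13}. For preperiodic orbits and $r=0$, our problem concerns common preperiodic points of $\vphi$ and $z^d$. Uniform bounds of that type go back to DeMarco--Krieger--Ye \cite{DKY20} and were proved for all pairs of maps of degree $d$ by Ji--Yap \cite{JY26}.

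\subsection{Proof sketch}
Write $x_n = \vphi^n(\alpha)$. We bound the rank of a set of $x_n$'s from below by showing that the functions $v \mapsto \log|x_n|_v$ are mostly carried by different places.

Suppose that $x_l, x_m, x_n$ are all $v$-adically close to a point $\beta$, where $l<m<n$. Then $\beta$ is nearly periodic at $v$, and this forces $x_{m-j}$ and $x_{n-j}$ to be close to the \emph{same} point of $\vphi^{-j}(\beta)$. Pulling back by $\vphi^j$ is Silverman's idea, and we let $j$ grow as Yap does. Because the two preimages agree, we need no pigeonhole argument over places or preimages. Bombieri's Thue--Siegel principle \cite{Bom82} applies at all places at once, and shows that such triple coincidences have little total weight. At archimedean places and places of bad reduction this works only while $n-l$ is small compared with $\h(x_l)$. The outcome is a gap principle: up to a logarithmic error, each interval $[N,2^N]$ contains $O(r)$ indices with $x_n \in \Gamma$.

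If the degree and height of the coefficients of $\vphi$ are at most $N$, Baker's method shows that the remaining places carry enough weight once $n$ exceeds a tower of exponentials in $N$ of bounded length. The gap principle covers the range below this tower. It remains to bound the coefficients of $\vphi$ by such a tower in terms of the first $O(r)$ indices. This is a problem of unlikely intersections in the space of rational maps. Over function fields we solve it with Ax's argument on differential forms \cite{Ax71, BMZ07}. Over number fields we combine the box principle with an effective Bogomolov theorem, in the spirit of \cite{Hab09, BHMZ10}.

Points of very small canonical height need a different argument, based on the energy method of Favre--Rivera-Letelier \cite{FRL06}. It is the source of the exponent $2$ in Theorem \ref{IntroTheorem3}.

\section{Background and Notations} \label{sec:Background}
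The letters $C$ and $c$ denote positive constants that depend only on $d$ and may change from line to line. Numbered constants $C_1, C_2,\ldots$ also depend only on $d$, but are fixed. For $N \geq 2$, we write $X \preccurlyeq N$ if $X$ is at most the result of applying $t \mapsto 2^t$ to $N$ a number of times that depends only on $d$.

From now on $K$ is either a number field or the function field of a curve over an algebraically closed field $k$ of characteristic zero. In the first case the places have weights $N_v = [K_v:\bb{Q}_v]/[K:\bb{Q}]$. In the second, $N_v = 1$ and $\log|x|_v = -\operatorname{ord}_v x$. In a finite extension we divide the weights in proportion to the local degrees. For a set of places $\Omega$ we write
$$\int_\Omega f = \sum_{v \in \Omega} N_v f(v),$$
and we omit $\Omega$ when it is the set of all places. Put $\|f\| = \int |f|$. Let $\epsilon_v = 1$ if $v$ is archimedean and $\epsilon_v = 0$ otherwise. All heights are logarithmic, and $h(\vphi)$ is the height of the coefficient vector of $\vphi$.

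For $x \in K^*$ let $\ell_x(v) = \log|x|_v$, so that $\|\ell_x\| = 2h(x)$. For a finite set $X \subseteq K^*$, let $\rk X$ be the dimension of the real span of the $\ell_x$. This is the rank of the group generated by $X$, taken modulo $k^*$ in the function field case.

Let $\|\cdot\|_v$ be the Euclidean norm at archimedean places and the maximum norm at the others. For points of $\bb{P}^1$ in homogeneous coordinates, set
$$\lambda_v(x,y) = -\log \frac{|x \wedge y|_v}{\|x\|_v\|y\|_v} \geq 0.$$
We often omit the subscript $v$. We have $\ell_x = \lambda(x,\infty) - \lambda(x,0)$,
$$\lambda_v(x,z) \geq \min\{\lambda_v(x,y),\lambda_v(y,z)\} - \epsilon_v \log 2,$$
and $0 \leq \int \lambda(x,y) - h(x) - h(y) \leq \log 2$ for $x \neq y$.

Let $F$ be a homogeneous lift of $\vphi$ over $K$, and let $|F|_v$ be the largest absolute value of a coefficient. We set
$$T = h(\vphi)+1, \qquad T_v = 2d \log|F|_v - \log|\Res F|_v + C_0\epsilon_v,$$
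with $C_0$ large enough that $T_v \geq \epsilon_v$. We call $v$ \emph{good} if $T_v = 0$, that is, if $v$ is a non-archimedean place of good reduction. By the product formula $\int T_v \leq CT$. Also $\int T_v \geq cT$, unless $K$ is a function field and $\vphi \in k(z)$.

\begin{lemma} \label{Local}
We have $|\h - h| \leq CT$. At each place $v$,
\begin{equation} \label{eq:Lipschitz}
\lambda_v(\vphi(x),\vphi(y)) \geq \lambda_v(x,y) - CT_v,
\end{equation}
and if $\vphi^j(x) \neq \beta$, then
\begin{equation} \label{eq:Pullback}
\Big|\lambda_v(\vphi^j(x),\beta) - \sum_{\gamma \in \vphi^{-j}(\beta)} e_\gamma(\vphi^j)\lambda_v(x,\gamma)\Big| \leq Cd^jT_v,
\end{equation}
where $e_\gamma$ denotes the ramification index at $\gamma$.
\end{lemma}

\begin{proof}
Scale $F$ at $v$ so that $|F|_v = 1$. The resultant identities give $|\log\|F(x)\|_v| \leq CT_v$ when $\|x\|_v = 1$. This gives the first claim by telescoping. It also gives \eqref{eq:Lipschitz}, because $x \wedge y$ divides $F(x) \wedge F(y)$. Using vectors of norm one, write $F(x) \wedge \beta = b\prod_\gamma (x \wedge \gamma)^{e_\gamma}$. Since $\vphi$ is surjective, the logarithm of the supremum of this form on the unit sphere is $O(T_v)$. By the lemmas of Gauss and Gelfond, so is $\log|b|_v$. This proves \eqref{eq:Pullback} for $j=1$, and the general case follows by iteration.
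\end{proof}

We now state the results that we quote. The \emph{index} at a point of $\bb{P}^1 \times \bb{P}^1$ of a nonzero form of bidegree $(d_1,d_2)$ is the least value of $i/d_1 + j/d_2$ over the exponents $(i,j)$ occurring in its Taylor expansion there. The following is a weak form of Dyson's lemma.

\begin{theorem}[\cite{Bom82, Vio85}] \label{Dyson}
In characteristic zero, take $m$ points of $\bb{P}^1 \times \bb{P}^1$ with distinct first coordinates and distinct second coordinates. If a nonzero form of bidegree $(d_1,d_2)$ has index at least $t_i \in [0,1]$ at the $i$th point, then $\sum_i t_i^2/2 \leq 1 + md_2/d_1$.
\end{theorem}

\begin{theorem} \label{UnitEquation}
Let $L$ be a number field or a function field as above, and let $S$ be a finite set of places containing the archimedean ones. Let $N \geq 2$ be an upper bound for the degree of $L$, its absolute discriminant and the norms of the finite places in $S$, or, for a function field, for the genus and $|S|$. There is $\kappa \preccurlyeq N$ such that all $u \in L \setminus \{0,1\}$ satisfy
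$$h(u) \leq \kappa\Big(1 + \int_{v \notin S} (|\ell_u| + |\ell_{1-u}|)\Big).$$
\end{theorem}

\begin{proof}
For function fields this follows from the Mason--Stothers inequality \cite{Mas84}. For number fields, let $H$ be the quantity in parentheses. The standard bounds for ideal classes and fundamental $S$-units \cite[Chapter 4]{EG15} give $u = aw$ and $1-u = a'w'$, where $w,w'$ are $S$-units and $h(a),h(a') \leq \kappa' H$ with $\kappa' \preccurlyeq N$. Now apply \cite[Theorem 1]{GY06} to $aw+a'w' = 1$. It bounds $h(w)$ by $\max\{h(a),h(a'),1\}$ times an explicit expression in the degree, $|S|$, the largest norm and the $S$-regulator. This expression is $\preccurlyeq N$.
\end{proof}

Next is the effective Bogomolov theorem for tori. We have enlarged each coset in the cited statement to the zero set of one binomial.

\begin{theorem}[{\cite[Theorem 1.2]{AV09}}] \label{Bogomolov}
For each $n \geq 2$ there is an integer $a(n) \geq 1$ with the following property. Let $Y \subseteq \bb{G}_m^n$ be a hypersurface over $\ovl{\bb{Q}}$ of degree at most $\Delta$, where $\Delta \geq 2$. The points of $Y$ whose coordinates have height at most $\Delta^{-a(n)}$ are covered by at most $\Delta^{a(n)}$ sets of the form $\{y^u = \gamma\}$, with $u \in \bb{Z}^n$ and $0 < \max|u_i| \leq \Delta^{a(n)}$.
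\end{theorem}

Finally we need two crude consequences of the geometric and arithmetic B\'ezout and Perron theorems \cite{DKS13}. Let $V \subseteq \bb{A}^{2d+1}$ be a $\bb{Q}$-irreducible variety of dimension $s$ whose degree and height are at most $N$.

\begin{enumerate}
\item[(E1)] If an integer polynomial $P$ of degree and height at most $N$ does not vanish on $V$, then the components of $V \cap \{P=0\}$ have degree and height $\preccurlyeq N$. The statement about degrees holds over any field.
\item[(E2)] Let $g_0,\ldots,g_s \in \bb{Q}(V)$ be quotients of integer polynomials of degree at most $D$ and height at most $N$, where $D \leq N$. Then they satisfy a nonzero integer polynomial relation of degree at most $C\deg(V)D^s$ and height $\preccurlyeq N$.
\end{enumerate}

\section{Reduction Steps} \label{sec:Reduction}
From now on $\vphi$ is non-monomial. Given an orbit $x_n = \vphi^n(x_0)$, we write $h_n = \h(x_n) = d^nh_0$. An \emph{index set} is a finite set $I$ of non-negative integers with $x_n \neq 0,\infty$ for $n \in I$, and we put $\rk I = \rk\{x_n \mid n \in I\}$.

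For $y \in K^*$ let $\vphi_y(z) = y^{-1}\vphi(yz)$, so that $h(\vphi_y) \leq h(\vphi) + (d+1)h(y)$. In Theorem \ref{IntroTheorem2}, at most $1 + \log_d^+(T/\h(\alpha))$ points of the orbit have canonical height less than $T$. Let $y$ be the first of the remaining points that lies in $\Gamma$, if there is one. Then $h(\vphi_y)+1 \leq C\h(y)$. Replacing $(\vphi,y)$ by $(\vphi_y,1)$ reduces Theorem \ref{IntroTheorem2} to the following statement, for a suitable $c_0 = c_0(d) > 0$.

\begin{theorem} \label{TheoremReduced}
Let $K$ be a number field. Assume that $x_0 = 1$ and $h_0 \geq c_0T$. Then every index set satisfies $|I| \leq C(\rk I + 1)$.
\end{theorem}

Next we choose the points that we will approximate. Recall that there are at most two exceptional points, that they form a totally invariant set, and that each satisfies $\vphi^{-2}(\gamma) = \{\gamma\}$. As $\vphi$ is not monomial, we can pick a non-exceptional point $\beta_0 \in \{0,\infty\}$. If one of $0,\infty$ is both periodic and non-exceptional, we take $\beta_0$ to be such a point.

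\begin{lemma} \label{Targets}
There is $j_0 = j_0(d)$ such that $\vphi^{-j_0}(\beta_0)$ contains three distinct non-periodic points $\beta_1,\beta_2,\beta_3$.
\end{lemma}

\begin{proof}
There are at most two totally ramified points. If three consecutive points of an orbit segment ending at $\beta_0$ were totally ramified, then $\beta_0$ would lie in a totally ramified cycle and would be exceptional. Hence $e_\gamma(\vphi^j) \leq d^j(1-1/d)^{\lfloor j/3 \rfloor}$ for $\gamma \in \vphi^{-j}(\beta_0)$. So this fibre has at least four points for some $j = j_0(d)$. At most one of them is periodic, since $\vphi^j$ is injective on periodic points.
\end{proof}

Most of our lower bounds for ranks come from the following form of the standard trace argument.

\begin{lemma} \label{Trace}
Let $f_1,\ldots,f_M$ be nonzero summable functions on the set of places that span a space of dimension $\rho$. Let $E_1,\ldots,E_M$ be sets of places such that no place lies in more than $q$ of them. Then
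$$\sum_{i} \|f_i\|^{-1}\int_{E_i}|f_i| \leq q\rho.$$
\end{lemma}

\begin{proof}
The left side is the trace of the matrix with entries $\|f_i\|^{-1}\int_{E_j} f_i \operatorname{sgn}(f_j)$. This matrix has rank at most $\rho$. The absolute values in each row sum to at most $q$, so every eigenvalue has modulus at most $q$.
\end{proof}

\section{Points of large height} \label{sec:Large}
We begin with a Thue--Siegel principle that places no restriction on the set of places. The proof is the classical one, as in \cite{Bom82}.

\begin{proposition} \label{ThueSiegel}
Let $Z \subseteq \bb{P}^1(K)$ consist of $s \geq 2$ points of height at most $H$, where $H \geq 1$. Let $x,y \in \bb{P}^1(K) \setminus Z$, and let $a \geq \max\{h(x), sH\}$ and $b \geq \max\{h(y),100s^2a\}$. Then
$$\int \max_{\gamma \in Z}\min\left\{\frac{\lambda(x,\gamma)}{a},\frac{\lambda(y,\gamma)}{b}\right\} \leq C\sqrt{s}.$$
\end{proposition}

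\begin{proof}
Put $\delta = 1/(32s)$ and $t = \sqrt{2(1-\delta)/s}$, so that $s^{-1/2} \leq t \leq 1$. Let $d_1 = \lfloor D/a \rfloor$ and $d_2 = \lfloor D/b \rfloor$, where $D$ will tend to infinity.

Requiring a form of bidegree $(d_1,d_2)$ to have index at least $t$ at $(\gamma,\gamma)$ for all $\gamma \in Z$ imposes $(1-\delta+o(1))d_1d_2$ linear conditions, each of height at most $Cd_1H$. By Siegel's lemma (\cite[Section 2.9]{BG06}, or Riemann--Roch over function fields), there is such a form $P \neq 0$ over $K$ with
$$h(P) \leq C\delta^{-1}d_1H + o(D) \leq CD.$$
The discriminant or genus of $K$ affects only the term $o(D)$.

Let $t_0$ be the minimum of $1$ and the index of $P$ at $(x,y)$. Theorem \ref{Dyson} gives $t_0^2/2 \leq \delta + (s+1)d_2/d_1 \leq 2\delta$, so $t_0 < t/2$. Hence some divided partial derivative $P^*$ of $P$ is nonzero at $(x,y)$, while its expansion at each $(\gamma,\gamma)$ involves only exponents with $i/d_1+j/d_2 \geq t/2$. We still have $h(P^*) \leq CD$.

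Fix $v$ and $\gamma$, and move $\gamma$ to $0$ by a linear isometry of $\|\cdot\|_v$. If $x$ and $y$ are scaled to have norm one, we obtain
$$\log|P^*(x,y)|_v \leq \log|P^*|_v + C\epsilon_vd_1 - \frac{t}{2}\min\{d_1\lambda_v(x,\gamma), d_2\lambda_v(y,\gamma)\}.$$
Choose the best $\gamma$ at each place and apply the product formula:
$$\frac{t}{2}\int \max_\gamma \min\{d_1\lambda(x,\gamma),d_2\lambda(y,\gamma)\} \leq h(P^*) + d_1h(x)+d_2h(y)+Cd_1 \leq CD.$$
Now divide by $D$ and let $D \to \infty$.
\end{proof}

The next proposition says that three points of an orbit are seldom close to a given point at the same places.

\begin{proposition} \label{Triple}
There is $C_1$ with the following property. Let $\beta \in \bb{P}^1(K)$ be a non-periodic point that is $0$, $\infty$, or an iterated preimage of one of them. Put $\nu_n = \lambda(x_n,\beta)/h_n$, and let $W \geq 2$ and $l<m<n$.
\begin{enumerate}
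\item If $h_l \geq W^{C_1}T$, then $\int_{v \text{ good}} \min\{\nu_l,\nu_m,\nu_n\} \leq 1/W$.
\item If $h_l \geq W^{C_1}(n-l)T$, then $\int \min\{\nu_l,\nu_m,\nu_n\} \leq 1/W$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R = d^j$ be the least power of $d$ exceeding $AW^2$, where $A = A(d) \geq 100$ is large. We choose $C_1$ after $A$.

Suppose first that $m-l$ or $n-m$ equals some $i < 3j$, and let $p$ and $p+i$ be the two indices concerned. By \eqref{eq:Lipschitz},
$$\min\{\lambda_v(x_p,\beta),\lambda_v(x_{p+i},\beta)\} \leq \lambda_v(\vphi^i(\beta),\beta) + CiT_v.$$
Since $\vphi^i(\beta) \neq \beta$, the right side has integral at most $CR^3T$. Dividing by $h_l$ gives both claims in this case.

Now suppose that both gaps are at least $3j$. Put $x = x_{m-j}$ and $y = x_{n-j}$, and let $\theta(v)$ be the least of $\lambda_v(x_l,\beta)$, $\lambda_v(x_m,\beta)$, $\lambda_v(x_n,\beta)$. Apply $\vphi^{m-l-j}$ to the pair $(x_l,x_n)$ and $\vphi^{n-l-j}$ to the pair $(x_l,x_m)$. The images are $(x,x_{m+n-l-j})$ and $(y,x_{m+n-l-j})$. So \eqref{eq:Lipschitz} gives
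\begin{equation} \label{eq:Shadow}
\lambda_v(x,y) \geq \theta(v) - C(n-l)T_v.
\end{equation}

Enlarge $K$ so that $Z = \vphi^{-j}(\beta)$ consists of $K$-points. These have height at most $CT$. As $\beta$ is not periodic, an orbit segment ending at $\beta$ passes through each critical point at most once. Thus $e_\gamma(\vphi^j) \leq 2^{2d-2}$ for $\gamma \in Z$, and in particular $2 \leq |Z| \leq R$. Put
$$D_v = T_v + \sum_{\gamma \neq \gamma' \in Z}\lambda_v(\gamma,\gamma'), \qquad \text{so that} \qquad \int D_v \leq CR^2T.$$
Fix $v$, and let $\gamma$ and $\gamma'$ be points of $Z$ nearest to $x$ and $y$ respectively. Every $\gamma'' \neq \gamma$ in $Z$ has $\lambda_v(x,\gamma'') \leq D_v$, and similarly for $y$. Hence \eqref{eq:Pullback} gives
\begin{equation} \label{eq:Nearest}
\lambda_v(x_m,\beta) \leq C\lambda_v(x,\gamma) + CRD_v, \qquad \lambda_v(x_n,\beta) \leq C\lambda_v(y,\gamma')+CRD_v.
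\end{equation}
If $\gamma \neq \gamma'$, then one of $\lambda_v(x,\gamma)$, $\lambda_v(x,y)$, $\lambda_v(y,\gamma')$ is at most $CD_v$. By \eqref{eq:Shadow} and \eqref{eq:Nearest} we then have $\theta(v) \leq CRD_v + C(n-l)T_v$. If $\gamma = \gamma'$ we use \eqref{eq:Nearest} directly. In either case,
$$\min\{\nu_l,\nu_m,\nu_n\} \leq C\max_{\gamma \in Z}\min\left\{\frac{\lambda_v(x,\gamma)}{h_m},\frac{\lambda_v(y,\gamma)}{h_n}\right\} + C\,\frac{RD_v+(n-l)T_v}{h_l}.$$

For $C_1$ large, Proposition \ref{ThueSiegel} applies with $a = 2h_m/R$ and $b = 2h_n/R$, since $b/a \geq R^3 \geq 100R^2$. So the first term has integral at most $CR^{-1/2}$, which is at most $1/(2W)$ for $A$ large. The second has integral at most $CR^3T/h_l$ over the good places, and at most $C(R^3+n-l)T/h_l$ over all places. Both claims follow.
\end{proof}

We apply this as follows. Given functions $\nu_n$ indexed by a set of at most $M$ elements, let $E_n$ be the set of places at which $\nu_n$ is one of the two largest, with ties broken arbitrarily. We call these the \emph{leading sets}. Each place lies in at most two of them. Outside $E_n$, the function $\nu_n$ is the minimum of a triple that contains it. So if all triple minima have integral at most $1/W$ over $\Omega$, then
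\begin{equation} \label{eq:Leading}
\int_{\Omega \setminus E_n}\nu_n \leq M^2/W.
\end{equation}
Our first application is the gap principle.

\begin{proposition} \label{Gap}
There is $C_2$ with the following property. Let $M \geq 2$, and let $I$ be an index set with $|I| \leq M$ and $h_n \geq M^{C_2}(1+\max I)T$ for all $n \in I$. Then $|I| \leq C(\rk I+1)$.
\end{proposition}

\begin{proof}
Discard the indices below $j_0$ and enlarge $K$ so that $\beta_1$ is a $K$-point. Let $E_n$ be the leading sets of the functions $\lambda(x_{n-j_0},\beta_1)/h_{n-j_0}$ for $n \in I$. Each of these functions has integral at least $1/2$. By Proposition \ref{Triple}(2) with $W = 4M^2$ and \eqref{eq:Leading}, its integral over $E_n$ is at least $1/4$. Since $|\ell_x| \geq \lambda(x,\beta_0)-\epsilon_v$, it follows from \eqref{eq:Pullback} that
$$\int_{E_n}|\ell_{x_n}| \geq \tfrac14 h_{n-j_0} - CT \geq c\|\ell_{x_n}\|.$$
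Lemma \ref{Trace} now gives $c|I| \leq 2\rk I$.
\end{proof}

The second application has no upper limit on the indices, but depends on the field of definition.

\begin{proposition} \label{Tail}
Suppose that $K$ is generated, over $\bb{Q}$ or over $k$, by the ratios of the coefficients of $\vphi$, and that $x_0 \in \bb{P}^1(K)$. Let $N \geq \max\{2,T\}$, and in the number field case assume also that $N \geq [K:\bb{Q}]$. There are $C_3$ and $\kappa \preccurlyeq N$ such that every index set $I$ with $h_n \geq (\kappa|I|)^{C_3}$ for all $n \in I$ satisfies $|I| \leq C(\rk I+1)$.
\end{proposition}

\begin{proof}
Again discard the indices below $j_0$. Let $Z = \vphi^{-j_0}(\beta_0)$ and $L = K(Z)$, so that $[L:K] \leq C$. Let $S$ consist of the places of $L$ that are not good, together with those at which two points of $Z$ have the same reduction.

The function $T_v + \sum_{\gamma \neq \gamma' \in Z}\lambda_v(\gamma,\gamma')$ has support $S$ and integral at most $CN$. In the number field case, it follows that the finite places of $S$ have norm $\preccurlyeq N$. The discriminant of $L$ is $\preccurlyeq N$ as well, because $L$ is generated by boundedly many numbers of degree and height at most $CN$. In the function field case $|S| \leq CN$, the field $K$ belongs to a projective curve of degree at most $N$, and $L/K$ is unramified outside $S$. So $L$ has genus at most $CN^2$.

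The M\"obius map that sends $\beta_1,\beta_2,\beta_3$ to $0,1,\infty$ changes heights by at most $CT$ and preserves $\lambda_v$ for $v \notin S$. Apply Theorem \ref{UnitEquation} to the image of $x_{n-j_0}$. Together with \eqref{eq:Pullback}, it gives $\kappa$ with $N \leq \kappa \preccurlyeq N$ such that
\begin{equation} \label{eq:GoodMass}
\int_{v \notin S}\lambda(x_n,\beta_0) \geq \sum_{i=1}^3\int_{v \notin S}\lambda(x_{n-j_0},\beta_i) \geq h_n/\kappa \qquad (n \in I).
\end{equation}

Suppose first that $\beta_0$ is periodic. For $n \in I$, choose $v_n \notin S$ at which $x_{n-j_0}$ has the same reduction as some $\beta_i$. The set $Z$ contains a periodic point, whose reduction differs from that of $\beta_i$. Hence the reduction of $\beta_i$ is not periodic, and $x_0,\ldots,x_{n-j_0}$ have distinct reductions. Thus $\ell_{x_n}(v_n) \neq 0$, while $\ell_{x_m}(v_n) \neq 0$ for at most $j_0+1$ indices $m<n$. Select the largest $n \in I$, delete the corresponding indices $m$, and repeat. This selects at least $|I|/(j_0+2)$ indices, on which the matrix $(\ell_{x_m}(v_n))$ is triangular and invertible. So $|I| \leq (j_0+2)\rk I$.

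Now suppose that $\beta_0$ is not periodic, and let $\gamma$ be the other point of $\{0,\infty\}$. By our choice of $\beta_0$, the point $\gamma$ is either non-periodic or exceptional. Define functions $f_n$ that vanish on $S$ as follows.

If $\gamma$ is non-periodic, let $f_n = \ell_{x_n}$ outside $S$, so that $|f_n| = \lambda(x_n,0)+\lambda(x_n,\infty)$ there. Let $E_n$ be the union of the leading sets for $\beta=0$ and $\beta=\infty$. If $\gamma$ is exceptional, let $f_n = \lambda(x_n,\beta_0)$ outside $S$, and let $E_n$ be the leading set for $\beta_0$. In this second case $\lambda(x_{n+2},\gamma) = d^2\lambda(x_n,\gamma)$ outside $S$, by \eqref{eq:Pullback}.

In both cases the $f_n$ span a space of dimension at most $\rk I+2$, and $\|f_n\| \geq h_n/\kappa$ by \eqref{eq:GoodMass}. Proposition \ref{Triple}(1) with $W = 4\kappa|I|^2$ and \eqref{eq:Leading} show that $\int_{E_n}|f_n| \geq \|f_n\|/2$. Lemma \ref{Trace} gives $|I| \leq 8(\rk I+2)$.
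\end{proof}

\section{Points of small height} \label{sec:Small}
We recall some potential theory on the Berkovich line from \cite[Chapters 8 and 10]{BR10} and \cite{FRL06}. Let $\mu_v$ be the equilibrium measure of $\vphi$, let $H_v = \lim d^{-n}\log\|F^n\|_v$, and let
$$g_v(x,y) = -\log|x \wedge y|_v + H_v(x)+H_v(y) - \frac{\log|\Res F|_v}{d(d-1)}$$
be the Arakelov--Green function. It has mean zero against $\mu_v$ in each variable. We have $|g_v-\lambda_v| \leq CT_v$, and $\int g_v(x,y) = \h(x)+\h(y)$ for $x \neq y$.

Write $\tau(\psi)$ for the integral of a function $\psi$ against a measure $\tau$. On signed measures of mass zero with continuous potentials, the energy $\mathcal{E}_v(\tau) = (\tau \otimes \tau)(g_v)$ is a non-negative quadratic form. So if $\psi$ is a potential of another such measure $\tau'$, then
\begin{equation} \label{eq:CS}
|\tau(\psi)|^2 \leq |\tau'(\psi)|\,\mathcal{E}_v(\tau).
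\end{equation}

Let $G_v(z) = H_v(z) - \log\max\{|z_0|_v,|z_1|_v\}$. This is a potential of the difference between $\mu_v$ and the standard measure on the unit circle (the Gauss point, if $v$ is non-archimedean). Its oscillation is at most $CT_v$. For $M \geq 3$ and a large constant $A = A(d)$, put
$$R_v = AT_v\log M.$$
Then $G_v$ varies by at most $CT_v/M$ on each chordal disc of radius $e^{-R_v}$. To see this, write $G_v = \sum_{j \geq 0} d^{-j-1}u \circ \vphi^j$, where $u(z) = \log\|F(z)\| - d\log\|z\|$ in the maximum norm. The terms with $d^j \geq M$ contribute at most $CT_v/M$. For the others we use \eqref{eq:Lipschitz} and the bound $|u(x)-u(y)| \leq \epsilon_v e^{CT_v-\lambda_v(x,y)}$, which holds when $\lambda_v(x,y) \geq CT_v$.

For archimedean $v$, let $\delta_y$ be the uniform probability measure on the chordal circle of radius $e^{-R_v}$ about $y$. For non-archimedean $v$, let it be the point mass at the Berkovich point of the corresponding disc, which is the Gauss point if $R_v = 0$. For a finite set $Y$ put $\tau_Y = \sum_{y \in Y}(\delta_y-\mu_v)$. The following estimate is essentially that of \cite{FRL06}, with the dependence on $\vphi$ made explicit.

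\begin{lemma} \label{Energy}
Let $Y \subseteq \bb{P}^1(K)$ have at most $M$ points, each with $\h(y) \leq dT/M$. Then
$$\int \mathcal{E}_v(\tau_Y) + \sum_{x \neq y \in Y}\int(\lambda_v(x,y)-R_v)^+ \leq CMT\log M.$$
The same holds with $5R_v$ in place of $R_v$, both here and in the definition of $\tau_Y$.
\end{lemma}

\begin{proof}
We have $(\delta_x \otimes \delta_y)(\lambda_v) \leq \min\{\lambda_v(x,y),R_v\} + C\epsilon_v/M$. For non-archimedean $v$ this is an equality. For archimedean $v$ it follows by applying Jensen's formula twice, each time after rotating the centre of the circle to $0$. By the continuity estimate for $G_v$, for $x \neq y$ we get
$$(\delta_x \otimes \delta_y)(g_v) \leq g_v(x,y) - (\lambda_v(x,y)-R_v)^+ + CT_v/M.$$
Also $(\delta_x \otimes \delta_x)(g_v) \leq R_v+CT_v$. The sum of the left sides over $Y \times Y$ is $\mathcal{E}_v(\tau_Y)$. Summing over $v$ proves the lemma, and the argument is the same with $5A$ in place of $A$.
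\end{proof}

Let $T_* = \inf_{y \in K^*}(h(\vphi_y)+1)$, which is at least $1$.

\begin{proposition} \label{Small}
Let $X \subseteq K^*$ be a finite set of rank $r$ with $\h(x) \leq T_*/|X|$ for all $x \in X$. In the function field case, assume that $\vphi_x \notin k(z)$ for all $x \in X$. Then $|X| \leq C(r+1)^2(\log(r+2))^{12}$.
\end{proposition}

\begin{proof}
Passing to a subset of size at least $(|X|-2d)/d$, we may assume that $\vphi$ maps $X$ injectively into $K^*$. We may also assume that $M = |X|$ is large in terms of $d$. Choose $y \in X$ to minimize $\sum_{x \in X} h(x/y)$, and replace $(\vphi,X)$ by $(\vphi_y,y^{-1}X)$. This does not increase the rank. Now $\h(x) \leq T/M$ on $X$, and $\int T_v \geq cT$. Below, $\avg$ denotes an average over $X$ or $X \times X$.

\emph{Step 1: $\avg h(x) \geq cT$.} For $Y = X$ or $Y = \vphi(X)$, inequality \eqref{eq:CS} gives
$$\Big|\sum_{y \in Y}G_v(y) - M\mu_v(G_v)\Big| \leq C\sqrt{T_v\mathcal{E}_v(\tau_Y)} + CT_v.$$
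Since $\int G_v(y) = \h(y)-h(y)$, Lemma \ref{Energy} implies
$$\avg h(\vphi(x)) \leq \avg h(x) + CT\sqrt{(\log M)/M}.$$
Suppose that $\avg h(x) \leq \zeta T$ for a small constant $\zeta = \zeta(d)$. For $M$ large, at least half of the $x \in X$ then satisfy $h(x)+h(\vphi(x)) \leq 6\zeta T$. The map $\vphi$ is determined by its values at $2d+1$ points, through a linear system in its coefficients.

Over a function field, Cramer's rule gives $h(\vphi) \leq C\zeta T$. This contradicts $h(\vphi) \geq 1$. Over a number field it gives $h(\vphi) \leq C\zeta T+C$, so $T \leq C$. The graph of $\vphi$ then contains $M/2$ points of height at most $C\zeta$. Since $\vphi$ is not monomial, $z^{u_1}\vphi(z)^{u_2}$ is non-constant for $u \neq 0$. So Theorem \ref{Bogomolov} bounds the number of such points in terms of $d$, which is again a contradiction.

By our choice of $y$, Step 1 gives $\eta = \eta(d)>0$ with
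\begin{equation} \label{eq:Spread}
\avg\|\ell_x-\ell_{x'}\| \geq 4\eta T.
\end{equation}
Let $\psi_v(z)$ be $\log|z|_v$ truncated to the interval $[-2R_v,2R_v]$. Write $\ell_x = t_x+s_x$, where $t_x(v) = \psi_v(x)$. If $s_x(v)$ and $s_{x'}(v)$ are nonzero and have the same sign, then $x$ and $x'$ are both near $0$ or both near $\infty$, and
\begin{equation} \label{eq:Spike}
\lambda_v(x,x')-R_v \geq \min\{|s_x(v)|,|s_{x'}(v)|\} + R_v/2.
\end{equation}

\emph{Step 2: the case $\avg\|s_x\| \geq \eta T$.} Let $E_x$ be the set of places at which $s_x$ is nonzero and is among the $q$ largest in absolute value of those with its sign, with ties broken arbitrarily. By \eqref{eq:Spike} and Lemma \ref{Energy},
$$q\sum_x\int_{v \notin E_x}|s_x| \leq CMT\log M.$$
So for a suitable $q \leq C\log M$ we have $\sum_x\int_{E_x}|\ell_x| \geq \eta MT/2$. Each place lies in at most $2q$ of the $E_x$, and $\|\ell_x\| \leq CT$. Lemma \ref{Trace}, applied to the nonzero $\ell_x$, gives $M \leq Cr\log M$, which suffices.

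\emph{Step 3: the case $\avg\|s_x\| < \eta T$.} Give the places that are not good the probability measure $\omega$ proportional to $N_vR_v$. In $L^2(\omega)$, consider
$$u_x(v) = (t_x(v)-\mu_v(\psi_v))/R_v, \qquad |u_x| \leq 4.$$
By \eqref{eq:Spread}, $\avg\|t_x-t_{x'}\| \geq 2\eta T$. Since $\int R_v$ is comparable to $T\log M$, we get
$$\theta := \avg\langle u_x,u_x\rangle \geq c/(\log M)^2.$$

The function $\psi_v$ is a potential of a difference of two probability measures and has oscillation $4R_v$. Form $\tau_Y$ using $5R_v$, so that $|\delta_y(\psi_v)-\psi_v(y)| \leq C\epsilon_v/M$. For $Y \subseteq X$, inequality \eqref{eq:CS} gives
$$R_v^2\Big|\sum_{y \in Y}u_y(v)\Big|^2 \leq 8R_v\mathcal{E}_v(\tau_Y)+C\epsilon_v.$$
By Lemma \ref{Energy}, every such subset sum has $L^2(\omega)$-norm at most $C\sqrt{M}$. Splitting $X$ according to the sign of $\langle u_x,u_y\rangle$, we conclude that
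\begin{equation} \label{eq:Rows}
\sum_{y \in X}|\langle u_x,u_y\rangle| \leq C\sqrt{M} \qquad (x \in X).
\end{equation}

It remains to undo the truncation. For this we pass to a random subset, a device used for matrix rigidity in \cite{KR98}. Let $n_v$ be the number of $x \in X$ with $s_x(v) \neq 0$. By \eqref{eq:Spike} and Lemma \ref{Energy}, $\omega(n_v^2) \leq CM$, so $\omega(n_v) \leq C\sqrt{M}$. Form $X' \subseteq X$ by keeping each point independently with probability $p = c'\theta/\sqrt{M}$, where $c' = c'(d)$ is small.

Let $\mathcal{G}$ be the Gram matrix of the $u_x$ with $x \in X'$. Let $\mathcal{G}'$ be the Gram matrix of their restrictions to the places at which $s_x$ vanishes for all $x \in X'$. At those places $t_x = \ell_x$, so $\mathcal{G}'$ has rank at most $r+1$. As $0 \leq \mathcal{G}' \leq \mathcal{G}$,
$$(\operatorname{tr}\mathcal{G}')^2 \leq (r+1)\operatorname{tr}(\mathcal{G}'^2) \leq (r+1)\operatorname{tr}(\mathcal{G}^2).$$
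On the other hand, taking expectations and using \eqref{eq:Rows},
$$\bb{E}\operatorname{tr}\mathcal{G}' \geq \theta pM - 16(p+p^2M)\,\omega(n_v) \geq \theta pM/2,$$
$$\bb{E}\operatorname{tr}(\mathcal{G}^2) \leq CpM+Cp^2M^{3/2} \leq CpM.$$
Therefore $r+1 \geq c\theta^2pM \geq c\sqrt{M}/(\log M)^6$, which gives the stated bound.
\end{proof}

\section{The function field case} \label{sec:FunctionField}
We now let the map vary and keep $x_0 = 1$. Normalize one coefficient of the map to be $1$, and use the others as coordinates on $\bb{A}^{2d+1}$. Then $x_n$ is a quotient of two integer polynomials of degree and height at most $Cd^n$, which have no common zero at a map of degree $d$.

Call an irreducible variety $V \subseteq \bb{A}^{2d+1}$ over $k$ \emph{admissible} if it has positive dimension, its generic member is a non-monomial map of degree $d$, and $1$ has infinite orbit under that map. An index set for $V$ is a finite set $I$ with $x_n \in k(V)^*$ for $n \in I$. We write $\rk_V I$ for the rank of the group generated by these functions modulo $k^*$. We first treat indices that are large compared with $\deg V$.

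\begin{lemma} \label{BoundedDegree}
Let $V$ be admissible of degree at most $N$, where $N \geq 2$. There is $N' \preccurlyeq N$ such that every index set $J \subseteq [N',\infty)$ for $V$ with $|J| \leq N$ satisfies $|J| \leq C(\rk_V J+1)$.
\end{lemma}

\begin{proof}
Let $M = C'N^3$ for a large integer $C' = C'(d)$, and take $N' \geq M+2$. A component of a general linear section of $V$ is a curve of degree at most $N$ on which the generic map $\vphi$ is still non-monomial of degree $d$, the points $x_0,\ldots,x_{\max J}$ are distinct, and $J$ is an index set. Let $K$ be its function field. Then $1 \leq h(\vphi) \leq N$ and $\rk J \leq \rk_V J$.

If $h_M > 1/M$, then $h_n \geq d^{n-M}/M$, and the lemma follows from Proposition \ref{Tail} for a suitable $N' \preccurlyeq N$. So assume that $h_M \leq 1/M$, and put $Y = \{x_0,\ldots,x_{M-1}\}$.

Call two points of $Y$ adjacent if they have the same reduction at some good place. By Lemma \ref{Energy} there are at most $CMN\log M$ adjacent pairs. So we can find distinct $y,y' \in Y$ such that at least $M/2$ other points of $Y$ are adjacent to neither. Let $w$ be a M\"obius map over $K$ sending $y,y'$ to $0,\infty$. For those $M/2$ points $x$, the functions $\ell_{w(x)}$ agree at all good places. Hence the $w(x)$ form a set of rank at most $2dN+1$.

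The map $w \circ \vphi \circ w^{-1}$ is not monomial, since the orbit of $y$ has at least three points. For $C'$ large, the conclusion of Proposition \ref{Small} fails for this map and this set. So one of its conjugates by a scaling is constant, and a point of our orbit is $1$ in the new coordinate. That is, there is a M\"obius map $\sigma$ over $K$ with $\sigma^{-1} \circ \vphi \circ \sigma \in k(z)$ and $x_n = \sigma(z_n)$, where $z_n \in \bb{P}^1(k)$ for all $n$.

Let $p = \sigma^{-1}(0)$ and $q = \sigma^{-1}(\infty)$. They are not both constant, because $\sigma(z_0) = 1$ and $\vphi \notin k(z)$. After a constant change of coordinate, $x_n = b(z_n-p)/(z_n-q)$ for $n \in J$, with $b \in K^*$. Let $m = |J|$. The vectors $e \in \bb{Z}^J$ with $\sum e_n = 0$ and $\prod x_n^{e_n} \in k^*$ form a lattice of rank $t \geq m-\rk J-1$. For each such $e$, the form
$$\omega_e = \sum_n \frac{e_n\,dz}{z-z_n} = \frac{P_e(z)\,dz}{\prod_n(z-z_n)}, \qquad \deg P_e \leq m-2,$$
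satisfies $p^*\omega_e = q^*\omega_e$. If $p$ or $q$ is constant, this forces $t = 0$. Otherwise, if $t \geq 2$, the $P_e$ define a map $\bb{P}^1 \to \bb{P}^{t-1}$ that takes the same value at the distinct non-constant points $p$ and $q$. So it is not birational onto its image. The image therefore has degree at most $(m-2)/2$, and it has degree at least $t-1$ because it spans $\bb{P}^{t-1}$. In all cases $t \leq \max\{1,m/2\}$, and so $m \leq 2\rk J+2$.
\end{proof}

To remove the dependence on $\deg V$, we use the kind of sparsity that Proposition \ref{Gap} provides. For $M \geq 2$ and $B \geq 1$, call $I$ \emph{$(M,B)$-sparse} if
$$|I| \leq M, \qquad |I \cap [0,M]| \leq B, \qquad |I \cap [N,2^N]| \leq B \ \text{ for all } N \geq M.$$
Subsets of such a set are again $(M,B)$-sparse, and
\begin{equation} \label{eq:Sparse}
|I \cap [N,N']| \leq CB \quad \text{whenever } N \geq M \text{ and } N' \preccurlyeq N.
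\end{equation}

\begin{proposition} \label{FunctionField}
Let $V$ be admissible, of any degree, and let $I$ be an $(M,B)$-sparse index set for $V$. Then $|I| \leq C(B+\rk_V I)$.
\end{proposition}

\begin{proof}
Put $\rho = \rk_V I$. We construct irreducible varieties $\bb{A}^{2d+1} = U_0 \supsetneq U_1 \supsetneq \cdots$ containing $V$, and numbers $M = N_0 \leq N_1 \leq \cdots$, with
$$\deg U_i \leq N_i, \qquad |I \cap [0,N_i]| \leq C(B+\rho).$$
There can be at most $2d+1$ steps, so the constants stay under control.

Given $U = U_i$, which is admissible because it contains $V$, take $N' \geq N_i$ as in Lemma \ref{BoundedDegree}. Let $C' = C'(d)$ be a large integer. If $I$ has fewer than $C'(\rho+1)$ elements in $[N',\infty)$, the proposition follows from \eqref{eq:Sparse}. Otherwise let $J$ consist of the first $C'(\rho+1)$ of them, and put $N = \max J$. By Lemma \ref{BoundedDegree}, $\rk_U J > \rho+2d+1$. We will find a polynomial of degree $\preccurlyeq N$ that vanishes on $V$ but not on $U$. Then (E1) and \eqref{eq:Sparse} provide $U_{i+1}$ and $N_{i+1}$.

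For $e \in \bb{Z}^J$ write $x^e = \prod_{n \in J} x_n^{e_n}$. Let $E$ be the $k$-span of the forms $d\log x^e$ on $U$, taken over those $e$ for which $x^e$ is constant on $V$. Taking residues shows that functions which are multiplicatively independent modulo $k^*$ have $k$-linearly independent logarithmic differentials. Hence
$$\dim_k E \geq \rk_U J - \rk_V J > \dim U.$$
Choose $\omega_1,\ldots,\omega_s \in E$ forming a basis of the $k(U)$-span of $E$. Then some $\omega_0 \in E$ equals $\sum_j f_j\omega_j$ with a non-constant coefficient, say $f_1$. All these forms are closed, so $\sum_j df_j \wedge \omega_j = 0$. Wedging with $\omega_2 \wedge \cdots \wedge \omega_s$ shows that
\begin{equation} \label{eq:Ax}
df_1 = \sum_{j=1}^s f_j'\omega_j \quad \text{for some } f_j' \in k(U).
\end{equation}

Each $\omega_j$ is a $k$-linear combination of the $dx_n/x_n$ with $n \in J$. So its coefficients have degree $\preccurlyeq N$, however large the exponents $e$ are. By Cramer's rule, applied to the $\omega_j$ and the differentials of equations for $U$, the $f_j$ and $f_j'$ are quotients of polynomials of degree $\preccurlyeq N$.

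If one of the denominators vanishes on $V$, we have our polynomial. If $V$ lies in the singular locus of $U$, we take a Jacobian minor. Otherwise \eqref{eq:Ax} can be restricted to $V$, where all the $\omega_j$ vanish. Then $f_1$ takes a constant value $\gamma$ on $V$, and we take the numerator of $f_1-\gamma$.
\end{proof}

\section{The number field case} \label{sec:NumberField}
We now prove Theorem \ref{TheoremReduced}. Normalize a nonzero coefficient of $\vphi$ to be $1$, and regard $\vphi$ as a point of $\bb{A}^{2d+1}(\ovl{\bb{Q}})$. Since $x_0 = 1$, we may take $K = \bb{Q}(\vphi)$. Let $M = |I|$, which we may assume is large in terms of $d$, and let $r = \rk I$.

\begin{lemma} \label{IsSparse}
The set $I$ is $(M,B)$-sparse for some $B$ with $r \leq B \leq C(r+\log M)$.
\end{lemma}

\begin{proof}
We have $h_n \geq c_02^nT$. So there is $N_0$ with $2\log_2M \leq N_0 \leq C\log M$ such that Proposition \ref{Gap} applies to $I \cap [N,2^{N/2}]$ for every $N \geq N_0$. One such interval covers $[N_0,M]$, and two of them cover $[N,2^N]$ when $N \geq M$.
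\end{proof}

The next proposition shows that $O(B)$ of the indices already bound the coefficients of $\vphi$.

\begin{proposition} \label{Complexity}
There is $C_4$ such that if $J \subseteq I$ and $|J| \geq C_4B$, then $[K:\bb{Q}]+T \preccurlyeq \max\{M,\max J\}$.
\end{proposition}

\begin{proof}
Let $V \subseteq \bb{A}^{2d+1}$ be a $\bb{Q}$-irreducible variety of dimension $s \geq 1$ containing $\vphi$. Let $N \geq \max\{M,\max J\}$ bound its degree and height. It suffices to find an integer polynomial of degree and height $\preccurlyeq N$ that vanishes at $\vphi$ but not on $V$. Indeed, starting from $\bb{A}^{2d+1}$ and applying (E1) at most $2d+1$ times, we then reach the Galois orbit of $\vphi$.

For $e \in \bb{Z}^J$, let $g_e \in \bb{Q}(V)$ be the function $\prod_{n \in J}x_n^{e_n}$. It is a unit in the local ring at $\vphi$. With $a(n)$ as in Theorem \ref{Bogomolov}, put
$$a_0 = 4d+4, \qquad a = a_0\max_{2 \leq n \leq 2d+2}a(n), \qquad A = a+3.$$
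Let $Q$ be an integer with $Q \geq Q_0 = \lceil C'Nd^N \rceil$, where $C' = C'(d)$ is large. Then $\sum_{n \in J}h(x_n) \leq QT$. Call $e \neq 0$ \emph{$Q$-small} if
$$\max|e_n| \leq Q \qquad \text{and} \qquad h(g_e(\vphi)) \leq 2Q^{-a-2}T.$$
Such a $g_e$ is a quotient of integer polynomials of degree at most $Q^2$ and height $\preccurlyeq Q$. By (E2), any $s+1$ functions chosen from these and the coordinates satisfy a relation of degree at most $Q^{a_0}$ and height $\preccurlyeq Q$.

\emph{Step 1: there are many small vectors.} Consider the vectors with entries in $\{0,\ldots,Q\}$ supported on a given set of $(A+2)r+1$ indices. The map $e \mapsto \frac12\sum e_n\ell_{x_n}$ sends them into a ball of radius $Q^2T$ in a normed space of dimension at most $r$. This ball is covered by at most $(1+2Q^{A+1})^r \leq (Q+1)^{(A+2)r}$ balls of radius $Q^{1-A}T$. So two of the vectors have a $Q$-small difference. Thus the span of the $Q$-small vectors meets every coordinate subspace of dimension $(A+2)r+1$ non-trivially. It therefore has codimension at most $(A+2)r$ in $\bb{Q}^J$.

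For $C_4$ large, this has two consequences for the functions $g_e$ with $Q$-small $e$.
\begin{enumerate}
\item[(i)] $\bb{Q}(V)$ is algebraic over the field that they generate.
\item[(ii)] Some $s+1$ of them are multiplicatively independent modulo $\ovl{\bb{Q}}^*$.
\end{enumerate}
For (i), let $k$ be the algebraic closure of that field inside an algebraic closure of $\bb{Q}(V)$, and let $V'$ be the Zariski closure over $k$ of the generic point of $V$. If (i) fails then $V'$ has positive dimension. It is then admissible, because the specialization $\vphi$ is non-monomial and $h_0>0$. But $\rk_{V'}J \leq (A+2)r \leq (A+2)B$, which contradicts Proposition \ref{FunctionField}. For (ii), apply Proposition \ref{FunctionField} to a component of $V$ over $\ovl{\bb{Q}}$. The rank of $J$ on it exceeds $(A+2)r+s$, so the $g_e$ generate a group of rank greater than $s$ modulo constants.

\emph{Step 2: the height.} Take $Q = Q_0$. By (i), we can choose a transcendence basis $g_1,\ldots,g_s$ of $\bb{Q}(V)$ among these functions. Each coordinate $\xi$ satisfies a relation $P(g_1,\ldots,g_s,\xi) = 0$ as above, and $P$ must involve $\xi$. Its leading coefficient in $\xi$ is a nonzero function on $V$. If this function vanishes at $\vphi$, its numerator is the polynomial we want. Otherwise
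$$h(\xi(\vphi)) \leq Q^{a_0}\sum_i h(g_i(\vphi)) + N_1 \leq CQ^{-2}T+N_1$$
with $N_1 \preccurlyeq N$. If this holds for every coordinate, then $T \leq T/2+CN_1$. So we may assume from now on that $T \preccurlyeq N$.

\emph{Step 3: the degree.} Now take $Q = \max\{Q_0,\lceil T \rceil\}$, so that $Q \preccurlyeq N$. Choose $g_0,\ldots,g_s$ as in (ii), and let $y = (g_0(\vphi),\ldots,g_s(\vphi))$. All conjugates of $y$ lie on one hypersurface of degree at most $Q^{a_0}$, and their coordinates have height at most $Q^{-a}$. By Theorem \ref{Bogomolov}, there is $u \neq 0$ with $\max|u_i| \leq Q^a$ such that the monomial with exponent $u$ takes a single value on a proportion at least $Q^{-a}$ of these conjugates.

Hence $y^u$ has degree at most $Q^a$ over $\bb{Q}$, and it has height at most $s+1$. Its minimal polynomial $P$ over $\bb{Z}$ therefore has degree and height $\preccurlyeq N$. The function $P(g_0^{u_0}\cdots g_s^{u_s})$ vanishes at $\vphi$, and it is nonzero on $V$ by (ii). Its numerator is the polynomial we want.
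\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremReduced}]
We claim that $M \leq CB$. If $M > C_4B$, let $J$ consist of the first $\lceil C_4B \rceil$ elements of $I$, and put $N = \max\{M,\max J\}$. Then $|I \cap [0,N]| \leq CB$, and Proposition \ref{Complexity} gives $[K:\bb{Q}]+T \preccurlyeq N$. Since $h_n \geq c_0d^n$, there is $N' \preccurlyeq N$ such that Proposition \ref{Tail} applies to $I \cap [N',\infty)$. So this set has at most $C(r+1)$ elements. By \eqref{eq:Sparse}, $I \cap [N,N']$ has at most $CB$ elements. This proves the claim.

By Lemma \ref{IsSparse} we now have $M \leq C(r+\log M)$, and hence $M \leq C(r+1)$.
\end{proof}

By Section \ref{sec:Reduction}, this proves Theorem \ref{IntroTheorem2}.

\section{Uniformity Statements} \label{sec:Uniform}

\begin{proof}[Proof of Theorem \ref{IntroTheorem1}]
By the Northcott property, $\bb{P}^1(K)$ contains finitely many preperiodic points, and $\h$ has a positive lower bound on its other points. Now apply Theorem \ref{IntroTheorem2}.
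\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroTheorem3}]
Let $X$ be a set of $M \geq 1$ points of the orbit that lie in $\Gamma$. We may assume that $\alpha$ is the first of them. Consider the subring of $\bb{F}$ generated by the following elements and their inverses: the nonzero coefficients of a lift of $\vphi$, its resultant, the points of $X$, and their nonzero differences. This ring is finitely generated, so it has a homomorphism to $\ovl{\bb{Q}}$. The image of $\vphi$ is non-monomial of degree $d$. The image of $X$ consists of $M$ distinct points of one orbit and generates a group of rank at most $r$. So we may assume that $\bb{F}$ is a number field $K$.

After conjugating by a scaling, which raises the rank by at most one, we may also assume that $T \leq 2T_*$. By Proposition \ref{Small}, at most $C(r+1)^2(\log(r+2))^{12}$ points of $X$ have canonical height at most $T_*/M$. The others, if there are any, lie in the forward orbit of a point of canonical height greater than $T/(2M)$. By Theorem \ref{IntroTheorem2} there are at most $c_2(r+2)+\log_d(2M)$ of them. Thus
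$$M \leq C(r+1)^2(\log(r+2))^{12} + \log_d(2M),$$
and the theorem follows.
\end{proof}

\end{document}
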